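# Exact polynomial-time rates for nested additive models via semidefinite programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nested additive models are functions of $d$ variables built from a fixed number of sums and $\beta$-smooth univariate functions. They include additive models with an unknown link and Kolmogorov–Arnold networks, and their minimax rate is that of a univariate problem. We study the best rate attainable in polynomial time, and show that it is governed by the effective dimension
$$D=\frac d\beta+\frac12\Big(1-\frac1\beta\Big).$$
With $n$ samples of noise variance $\sigma^2$, and for $D\ge2\beta$, a semidefinite program estimates networks of any fixed depth at the rate $(\sigma^2/n)^{2\beta/(2\beta+D)}$, up to an arbitrarily small power of $n$. We complement this bound with a reduction from the partite hypergraph planted clique problem. If that problem is hard, then for $\beta>2$ and large $d$ no polynomial-time estimator improves the exponent uniformly in the noise level, even with only two layers. For a Lipschitz link and components of smoothness $\alpha\ge3$, we determine the exponent in every dimension. In that case, under the same conjecture and with unit noise, the minimax exponent is attainable in polynomial time if and only if $d\le(\alpha+1)/2$.

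## 1 Introduction

Structural assumptions are the usual remedy for the curse of dimensionality in non-parametric regression. A general $\beta$-smooth function of $d$ variables can be estimated with squared error of order $n^{-2\beta/(2\beta+d)}$, whereas an additive function $\sum_jf_j(x_j)$ can be estimated at the univariate rate $n^{-2\beta/(2\beta+1)}$ [19]. For additive models, this gain has no computational price. Raskutti, Wainwright and Yu [16] showed that a convex program remains minimax-optimal even when the active coordinates must be selected from a much larger set.

The next step is to compose additive layers. The simplest example is the additive model with an unknown link,
$$f^*(x)=F\Big(\sum_{j=1}^df_j(x_j)\Big).\tag{1}$$
Horowitz and Mammen [11] proved that the univariate rate persists for model (1), and for its nested versions of any fixed depth. Results of this kind underlie the statistical theory of deep networks [1, 17], and the nested models have reappeared as Kolmogorov–Arnold networks [14]. These guarantees concern near-global minimizers of non-convex criteria, so they leave open what an efficient method can achieve (see, e.g., the discussion [18]).

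This paper makes three contributions to that question. The first is a convex estimator for networks of any depth. Theorem 1 shows that a semidefinite program attains effective dimension $D=d/\beta+(1-1/\beta)/2$ whenever $D\ge2\beta$. The program searches over polynomial approximations to the hidden units on small cubes, and it uses the fact that distant cubes share the same univariate functions.

The second is a lower bound with the same exponent, including the fractional term in $D$. Theorem 2 embeds a hypergraph planted clique instance in model (1). The clique is hidden in the slopes of the components at many scales, and in the spectrum of the link. The bound applies to all polynomial-time estimators, provided that the noise variance exceeds an explicit power of $n$. Unit noise suffices when $D\le2\beta$.

The third concerns Lipschitz links. Theorem 3 gives an estimator with no restriction on the dimension. Together with Theorem 2, it identifies the dimension at which computation begins to cost statistical accuracy.

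Section 2 introduces the models and the hardness conjecture. Section 3 states the results and compares them with past work. Section 4 contains the proofs, with technical lemmas deferred to the appendices, and Section 5 discusses what remains open.

## 2 Background and problem set-up

### 2.1 Nested additive models

For $\beta\ge1$ and $k=\lceil\beta\rceil-1$, let $\mathbb B^\beta$ be the set of functions $g:\mathbb R\to\mathbb R$ with $|g^{(j)}|\le1$ for $j\le k$ and $|g^{(k)}(s)-g^{(k)}(t)|\le|s-t|^{\beta-k}$. Let $\mathcal G_{d,\alpha,\gamma}$ be the class of functions (1) on $[0,1]^d$ with $f_j\in\mathbb B^\alpha$ and $F\in\mathbb B^\gamma$.

Let $\mathcal F_{d,L,\beta}$ be the class of functions $f=z_{d+L}$ defined by $z_j=x_j$ for $j\le d$ and
$$z_v=\sum_{u<v}g_{vu}(z_u),\qquad g_{vu}\in\mathbb B^\beta,\qquad v=d+1,\dots,d+L.$$
Since any $g_{vu}$ may vanish, this class contains every architecture with at most $L$ units. In particular, it contains $\mathcal G_{d,\beta,\beta}$ when $L\ge2$.

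We observe $n$ independent pairs
$$y_i=f^*(x_i)+\sigma w_i,$$
with $x_i$ uniform on $[0,1]^d$ and $w_i$ standard normal. The noise level is $\sigma^2=n^a$ for a fixed $a\in[0,1)$, and $\bar n=n/\sigma^2$ is the effective sample size. The case $a=0$ is regression with unit noise. Larger values of $a$ approach the white noise model, in which composite functions have also been studied [10, 12].

We write $\|\cdot\|_2$ and $\|\cdot\|_n$ for the population and empirical $L^2$ norms. The risk of $\hat f$ is $\mathbb E\|\hat f-f^*\|_2^2$. The dimension, the smoothness and $L$ are fixed, and constants may depend on them. We set
$$D(d,\beta)=\frac d\beta+\frac12\Big(1-\frac1\beta\Big)=\frac12+\frac{d-1/2}{\beta}.$$

### 2.2 Polynomial-time estimators and planted cliques

A polynomial-time estimator is a randomized algorithm that, given the sample and a point $x$, returns $\hat f(x)$ in time polynomial in $n$. The degree of the polynomial may depend on all fixed parameters. As is customary, algorithms may compute with real numbers and draw uniform and Gaussian variables; see [15] on the passage to finite precision.

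The *polynomial-time exponent* $\rho_a(\mathcal F)$ is the supremum of the $\rho$ for which some polynomial-time estimator has risk $O(\bar n^{-\rho})$ uniformly over $\mathcal F$.

Our lower bound rests on the partite hypergraph planted clique conjecture of Brennan and Bresler [2]. Divide a vertex set into $R$ blocks of size $K$. Under the null hypothesis, each set of $k$ vertices is an edge independently with probability $1/2$. Under the alternative, one vertex is chosen uniformly from each block, and all $k$-sets of chosen vertices are made edges as well.

**Conjecture HPC.** *Fix $k\ge3$ and $\tau>0$. Along no sequence with $R\to\infty$ and $K\asymp R^{1+\tau}$ is there a polynomial-time test whose two error probabilities both tend to zero.*

Here the clique is polynomially smaller than the square root of the number of vertices. The upper bounds do not use the conjecture.

### 2.3 Cells, charts and bins

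Given a resolution $\lambda$ and a smoothness $\beta$, set
$$m=\lceil\lambda^{-1/\beta}\rceil,\qquad N=\lceil1/(m\lambda)\rceil,\qquad\text{so that}\quad m^d\sqrt N\asymp\lambda^{-D(d,\beta)}.\tag{2}$$
We will always have $n^{-O(1)}\le\lambda\le1$. Divide the cube into $m^d$ *cells* of side $1/m$, each with local coordinates in $[0,1]^d$.

Fix a large constant $C_0$. A *chart* consists of a cell $c$ and a polynomial $P$ in its local coordinates, of degree at most $C_0$ and with integer coefficients. The constant term is at most $C_0/\lambda$ in absolute value, and the other coefficients are at most $C_0N$. There are polynomially many charts.

The *bins* of a chart are the sets $E_b=\{x\in c:\lfloor P(x)\rfloor=b\}$. The relevant indices $b$ lie in an interval of $O(N)$ integers around $P(0)$, which we call the range of the chart. A *dyadic interval* is a set of integers of the form $[2^jl,2^j(l+1))$.

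**Lemma 1.** *The range of each chart can be partitioned into $O(\log^2n)$ dyadic intervals $I$ with the following property. Either all bins indexed by $I$ have volume at most $n^{-2}$, or all have volume in $(v/2,v]$ for some power of two $v>n^{-2}$.*

*Proof.* The volume of the fibers of a semialgebraic family is definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ [6]. In such a structure, the sets in a definable family of subsets of $\mathbb R$ are unions of a uniformly bounded number of intervals [9]. Apply these facts to the volume of $\{t\in[0,1]^d:b\le P(t)<b+1\}$, with $b$ and the coefficients of $P$ as real parameters. Each of the $O(\log n)$ volume levels is then a union of $O(1)$ intervals of indices, and each such interval splits into $O(\log n)$ dyadic ones. ∎

Bin volumes can be computed to any inverse-polynomial accuracy by counting grid points. Every comparison of volumes below can be given a constant-factor margin, so we treat the volumes as known.

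The following informal picture explains the exponent. On each cell, the argument of the link is within $O(\lambda)$ of $\lambda P$ for some chart, so the regression function is described by about $N$ bin values. Estimating these values separately on each cell would cost $m^dN$ degrees of freedom. However, many cells display the same values, and two noisy vectors of length $N$ can be compared once their squared distance exceeds $\sqrt N$. This suggests the cost $m^d\sqrt N$ in (2).

## 3 Main results and their consequences

### 3.1 A semidefinite estimator

Let $\bar D=\max\{D(d,\beta),2\beta\}$, let $\delta_0\asymp\bar n^{-1/(2\beta+\bar D)}$ be a power of two, and fix a small $\tau>0$. For each power of two $\delta\in[\delta_0,1]$, we use the charts at resolution $\lambda=\delta n^{-\tau}$.

Call a subset of a cell *simple* if it is defined by at most $C_0$ polynomial inequalities of degree at most $C_0$, with integer coefficients bounded by $n^{C_0}$. For a dyadic interval $I$, let $\Theta_I$ consist of all $\theta=(c,P,k,A)$ such that:

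- $(c,P)$ is a chart whose range contains $I$, and $\operatorname{vol}(E_b)\le2m^{-d}/|I|$ for all $b\in I$;
- $k\le C_0$ is a non-negative integer, and $A\subset c$ is simple.

With $\{P\}$ denoting the fractional part, define the features $\phi_{\theta,b}=\{P\}^k\mathbf 1_{A\cap E_b}$ for $b\in I$.

Set $\Lambda_{\theta\theta'}=|I|$ if $\theta$ and $\theta'$ have the same cell, and $\Lambda_{\theta\theta'}=|I|^{1/2}$ otherwise. For a matrix $M\in\mathbb R^{\Theta_I\times I}$, define the norm
$$\|M\|_I=\min\Big\{\frac12\sum_{\theta,\theta'}\Lambda_{\theta\theta'}|Q_{\theta\theta'}|+\frac12\operatorname{tr}R\ :\ \begin{pmatrix}Q&M\\M^T&R\end{pmatrix}\succeq0\Big\}.$$
For a collection $M=(M^{\delta,I})$ of such matrices, put
$$f_M=\sum_{\delta,I}\sum_{\theta,b}M^{\delta,I}_{\theta,b}\,\phi_{\theta,b},\qquad\mathcal P(M)=\sum_{\delta,I}\frac{\|M^{\delta,I}\|_I}{\sqrt{m^d|I|}},$$
where $m$ and the features depend on $\delta$. We solve
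$$\min_M\ \frac1n\sum_{i=1}^n\big(y_i-f_M(x_i)\big)^2\quad\text{subject to}\quad\mathcal P(M)\le\varrho:=n^{\tau\bar D}\delta_0^{\beta-\bar D/2}\tag{3}$$
to within $1/n$. The estimate $\hat f$ is the solution, clipped to $[-d-L,d+L]$. Problem (3) is a semidefinite program of polynomial size with a bounded feasible set, so this takes polynomial time.

### 3.2 Upper bound

**Theorem 1.** *Let $\beta\ge1$, and let $d$, $L$ and $a$ be arbitrary. For every $\eta>0$, there are choices of $\tau$ and $C_0$ for which the estimator (3) satisfies*
$$\sup_{f^*\in\mathcal F_{d,L,\beta}}\mathbb E\|\hat f-f^*\|_2^2\le C\,n^\eta\,\bar n^{-2\beta/(2\beta+\bar D)}.$$

**Remarks.** The exponent does not depend on the depth or the width of the network, and the architecture need not be known. No identifiability, monotonicity or non-degeneracy is assumed. The running time is a polynomial of large degree, so the theorem identifies an attainable rate and does not supply a practical method.

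### 3.3 Computational lower bounds

**Theorem 2.** *Assume Conjecture HPC. Let $d\ge2$ and $\alpha,\gamma\ge1$, and let $\frac12<D'\le\min\{d/2,D(d,\alpha)\}$. If $a\ge\frac12-\frac\gamma{D'}$, then*
$$\rho_a(\mathcal G_{d,\alpha,\gamma})\le\frac{2\gamma}{2\gamma+D'}.$$

The condition on $a$ always holds for $a=1/2$, and it holds for unit noise when $D'\le2\gamma$. The inequality $D(d,\beta)\le d/2$ is equivalent to $d(\beta-2)\ge\beta-1$. Combining the two theorems gives our main conclusion.

**Corollary 1.** *Assume Conjecture HPC. Let $\beta>2$, $L\ge2$ and $d\ge\max\big\{\frac{\beta-1}{\beta-2},\,2\beta^2-\frac{\beta-1}2\big\}$. For every $a\ge\frac12-\frac\beta{D(d,\beta)}$,*
$$\rho_a(\mathcal F_{d,L,\beta})=\rho_a(\mathcal G_{d,\beta,\beta})=\frac{4\beta^2}{4\beta^2+2d+\beta-1}.$$

For example, if $\beta=3$ and $d\ge17$, the polynomial-time exponent is $18/(d+19)$. The minimax exponent is $6/7$, and ignoring the structure gives $6/(d+6)$. For $\beta=2$ and $d\ge8$, the two theorems place the effective dimension at $a=1/2$ between $d/2$ and $d/2+1/4$.

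The large noise in Corollary 1 is needed by our reduction. The next result gives unconditional evidence, in the low-degree framework [13], that the same exponent governs bounded noise. Consider responses $y_i\in\{-1,1\}$ with conditional mean $f(x_i)$. Theorem 1 holds in this model with $\bar n=n$, as noted in its proof.

**Proposition 1.** *Let $d\ge2$, $\alpha,\gamma\ge1$, $\eta>0$ and $D'=\min\{d/2,D(d,\alpha)\}$. There are a constant $c>0$ and, along a sequence $n\to\infty$, priors on $f$ with the following properties.*

*(a) With probability tending to one, $f\in\mathcal G_{d,\alpha,\gamma}$ and $\|f\|_2^2\ge n^{-2\gamma/(2\gamma+D')-\eta}$.*

*(b) Let $T$ be any polynomial of degree at most $n^c$ in the binary responses, with coefficients depending on the design. Then $|\mathbb E_1T-\mathbb E_0T|=o(\sqrt{\operatorname{var}_0T})$, where the subscripts refer to the prior and to $f=0$.*

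### 3.4 Comparison with other estimators

Horowitz and Mammen [11] compute their estimator by backfitting, without a guarantee of reaching the near-minimum that their theory requires. Under Conjecture HPC, no efficient method can attain their rate in general. With $\alpha=\gamma=2$, $d=3$ and unit noise, Theorem 2 limits the exponent to $8/11$, against the minimax value $4/5$. The lower bound also passes to every larger class, such as the compositional classes of [1, 17] that contain model (1). Our hard links oscillate, so the bound does not apply under the monotonicity condition that [11] uses to identify the components.

The closest precursor of our upper bounds is due to Juditsky, Lepski and Tsybakov [12], who estimate $F(u(x))$ by adapting to the local level sets of $u$. For a Lipschitz link and $1<\alpha\le2$, their sup-norm rate has effective dimension $1+(d-1)/\alpha$, which is the cost $m^dN$ above. Charts are a version of their idea. The replacement of $N$ by $\sqrt N$ comes from sharing information between cells.

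Giordano, Ray and Schmidt-Hieber [10] prove that Gaussian process regression is suboptimal for model (1), which is a bound for one family of methods. Hardness results for learning networks, such as [7], let the input dimension grow. Here the dimension is fixed and the object of study is the exponent.

Several tools are borrowed. The norm $\|\cdot\|_I$ is modelled on the semidefinite relaxation of sparse PCA [8], and we analyze the relaxation through its Gaussian complexity as in [5]. Reductions from hypergraph cliques to tensor problems appear in [2, 21]. The conversion of edges to Gaussian variables follows [3, 15], and the subsequent linear step follows [2]. The estimator in Theorem 3 is a form of non-local means [4].

### 3.5 Upper bounds for a Lipschitz link

Theorem 1 never gives an exponent above $1/2$. For a Lipschitz link, matching cells directly removes this limitation.

**Theorem 3.** *Let $\alpha\ge1$, let $d$ and $a$ be arbitrary, and set $D_+=\max\{1,D(d,\alpha)\}$. There is a polynomial-time estimator with*
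$$\sup_{f^*\in\mathcal G_{d,\alpha,1}}\mathbb E\|\hat f-f^*\|_2^2\le C(\log n)^3\,\bar n^{-2/(2+D_+)}.$$

**Corollary 2.** *Assume Conjecture HPC, and let $\alpha\ge3$ and $d\ge2$. Then $\rho_a(\mathcal G_{d,\alpha,1})=2/(2+D_+)$ whenever $a\ge\frac12-\frac1{D(d,\alpha)}$. This includes unit noise when $d\le(3\alpha+1)/2$. Moreover, with unit noise, the minimax exponent $2/3$ is attainable in polynomial time if and only if $d\le(\alpha+1)/2$.*

*Proof.* Here $D(d,\alpha)\le d/2$. The first claim follows from Theorems 2 and 3 and the univariate minimax bound $\rho_a\le2/3$. For the last claim, note that $D(d,\alpha)\le1$ exactly when $d\le(\alpha+1)/2$. Otherwise, apply Theorem 2 with $D'=\min\{D(d,\alpha),2\}>1$. ∎

For instance, with $\alpha=5$ and unit noise, the exponent is $2/3$ for $d\le3$ and $10/(d+12)$ for $3\le d\le8$.

## 4 Proofs

Throughout, $c$ and $C$ denote positive constants whose values may change, and the sample size is sufficiently large. The letter $c$ also labels cells, where no confusion can arise.

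### 4.1 Proof of Theorem 1

The proof rests on two lemmas, proved in Appendices A and B. The first shows that the relaxation has small Gaussian complexity.

**Lemma 2.** *For small $\tau$, we have $\ \mathbb E\sup_{\mathcal P(M)\le1}\big|\frac1n\sum_iw_if_M(x_i)\big|\le C\sqrt{\log n/n}$.*

The second shows that the relaxation nearly contains the model.

**Lemma 3.** *For large $C_0$ and every $f^*\in\mathcal F_{d,L,\beta}$, there is an $M$ with $\mathcal P(M)\le\varrho$ and $\|f_M-f^*\|_\infty\le C\delta_0^\beta$.*

Let $\mathcal K=\{f_M:\mathcal P(M)\le\varrho\}$, and let $\tilde f$ be the solution of (3) before clipping. Comparing $\tilde f$ with the function from Lemma 3 gives the basic inequality
$$\|\tilde f-f^*\|_n^2\le C\delta_0^{2\beta}+\frac1n+4\sigma\sup_{f\in\mathcal K}\Big|\frac1n\sum_iw_if(x_i)\Big|.$$
Clipping does not increase the left side.

The squared difference between a clipped value and $f^*(x)$ is a Lipschitz function of the unclipped value. By symmetrization and contraction, $\mathbb E\big[\|\hat f-f^*\|_2^2-\|\hat f-f^*\|_n^2\big]$ is therefore at most a constant times the Gaussian complexity of $\mathcal K$. Since $\sigma/\sqrt n\asymp\delta_0^{\beta+\bar D/2}$, Lemma 2 yields
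$$\mathbb E\|\hat f-f^*\|_2^2\le C\delta_0^{2\beta}+C\sigma\varrho\sqrt{\frac{\log n}n}\le Cn^{\tau\bar D}\sqrt{\log n}\;\delta_0^{2\beta}.$$
Taking $\tau<\eta/\bar D$ completes the proof. For binary responses the noise is bounded and conditionally centered, so symmetrization and contraction bound the noise term by the same complexity. ∎

### 4.2 Proof of Theorem 2

The function $D(d,\cdot)$ is continuous and strictly decreasing, with limit $1/2$. It equals $d/2$ at $(2d-1)/(d-1)$. We increase $\alpha$ until $D:=D(d,\alpha)$ is slightly below $D'$. The functions constructed below also belong to the class with the original $\alpha$, by Lemma 4. It therefore suffices to prove $\rho_a\le2\gamma/(2\gamma+D)$ under the strict conditions
$$(\alpha-1)(d-1)>d\qquad\text{and}\qquad a>\frac12-\frac\gamma D.\tag{4}$$
In particular, $\alpha>2$.

#### 4.2.1 Constructing the hard functions

Fix a small $\tau>0$ and large integers $\ell$ and $q$, chosen in this order. Let $r\to\infty$ through the even integers, and put
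$$K=\lceil r^{1+\tau}\rceil,\quad\Omega=r^{\alpha(q+2\ell+1)},\quad\vartheta=r^{-(\alpha-1)/d},\quad B=\lfloor r^{-\tau}/\vartheta\rfloor.$$

*Ramps.* Let $\varphi$ be a smooth function of period one that equals $t$ for $|t|\le\frac12-r^{-\ell}$, vanishes near the half-integers, and satisfies $|\varphi^{(p)}|\le C_pr^{\ell p}$. For each *level* $i\in[q]$, let $g_i(t)=r^{-i}\varphi(r^it)$. Let $c_i(t)$ be the integer nearest to $r^it$, reduced modulo $r$. Thus $c_i$ changes only where $g_i$ vanishes identically nearby. Write $\mathbf c(x)=(c_i(x_j))_{j,i}$.

*Slopes and frequencies.* Level $i$ owns the $d$ *slots* $s$ with $d(i+2\ell)<s\le d(i+2\ell+1)$. With all digits in $\{0,\dots,B-1\}$, define
$$W_{ji}=\Big\{\sum_{s\text{ owned by }i,\ s\not\equiv j\ (\mathrm{mod}\ d)}\omega_s\vartheta^s\Big\},\qquad V=\Big\{\Omega\Big(1+\sum_{\text{all slots }s}\nu_s\vartheta^s\Big)\Big\}\subset[\Omega,2\Omega].$$
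Each slot is left empty by one coordinate. That coordinate will serve to read the corresponding digit of the frequency.

The slots beyond $s$ contribute at most $2r^{-\tau}\vartheta^s$ to any of these sums, so distinct digit strings give distinct numbers. By (4), $|W_{ji}|=B^{d-1}\ge K$ for small $\tau$. Also,
$$|V|=B^{dq}\ge(rK)^{q'},\qquad\text{where}\quad q'=\Big\lfloor\frac{q(\alpha-1-d\tau)}{2+2\tau}\Big\rfloor.$$

*Features.* Let $k=dq+q'$ and $\mathcal I=([r]\times[K])^k$, and label the first $dq$ factors by the pairs $(j,i)$. Fix injections $[K]\to W_{ji}$ and $([r]\times[K])^{q'}\to V$. An index $\iota\in\mathcal I$ then specifies an array $\mathbf c$ of residues modulo $r$, slopes $\omega_{ji}\in W_{ji}$ and a frequency $\nu\in V$. Set
$$\phi_\iota(x)=\mathbf 1[\mathbf c(x)=\mathbf c]\cos\Big(\nu\sum_jf_{j,\omega}(x_j)\Big),\qquad f_{j,\omega}(t)=t+\sum_i\omega_{ji}g_i(t).$$

*Planted functions.* In each factor of $\mathcal I$, choose one element of $[K]$ for every element of $[r]$. Let $S\subset\mathcal I$ be the product of the resulting sets, so that $|S|=r^k$. These choices define slope tables $\omega_{ji}(\cdot)$ and a set $V_S$ of $r^{q'}$ frequencies.

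Let $(\zeta_\nu)_{\nu\in V}$ be independent random signs, and let $\zeta_\iota$ be the sign attached to the frequency of $\iota$. With $\mu=1/\log r$, $\epsilon=\Omega^{-\gamma}$ and $\kappa=\mu\epsilon r^{-q'/2}$, define
$$f_S=\kappa\sum_{\iota\in S}\zeta_\iota\phi_\iota.\tag{5}$$
This function has the form (1), with
$$f_j(t)=t+\sum_i\omega_{ji}(c_i(t))\,g_i(t),\qquad F(t)=\kappa\sum_{\nu\in V_S}\zeta_\nu\cos(\nu t).$$

**Lemma 4.** *For each $S$, with probability $1-o(1)$ over the signs, $f_S\in\mathcal G_{d,\alpha',\gamma}$ for any given $\alpha'\in[1,\alpha]$, and*
$$\|f_S\|_\infty\le\epsilon,\qquad\|f_S\|_2^2\ge c\mu^2\epsilon^2.$$

The key fact is that the features are nearly orthogonal.

**Lemma 5.** *For every $e\in\mathbb R^{\mathcal I}$,*
$$\Big\|\sum_\iota e_\iota\phi_\iota\Big\|_2^2\le\Gamma\|e\|_2^2,\qquad\text{where}\quad\Gamma=Cr^{-dq}K^{d(q/\ell+1)}.$$

These lemmas are proved in Appendices C and D.

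#### 4.2.2 Choosing the sample size

Let $n$ be the largest integer with
$$\bar n=n^{1-a}\le\frac{\Omega^{2\gamma}r^{q'}}{100\,\Gamma}.\tag{6}$$
By taking $\tau$ small, $\ell$ large and $q/\ell$ large, we can make the limits as $r\to\infty$ of
$$\frac{\log\bar n}{\log\Omega}\qquad\text{and}\qquad\frac{\log|\mathcal I|}{\log\Omega}$$
arbitrarily close to $2\gamma+\frac{d+(\alpha-1)/2}\alpha=2\gamma+D$ and to $2D$, respectively. The second condition in (4) says that $(2\gamma+D)/(1-a)>2D$. We may therefore assume that $n\ge r|\mathcal I|$ and $\bar n\epsilon^2\ge r$.

Suppose that a polynomial-time estimator has risk $O(\bar n^{-\rho})$ for some $\rho>2\gamma/(2\gamma+D)$. The parameters can then be chosen so that its risk is also $O(\epsilon^2r^{-c})$. We use this estimator to test for a clique.

#### 4.2.3 From hypergraphs to regression samples

Take a $k$-uniform instance with $R=kr$ blocks of size $K$, and divide the blocks into $k$ groups of $r$. The $k$-sets with one vertex in each group are indexed by $\mathcal I$. Under the alternative, those inside the clique form a set $S$ as above.

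We first convert edges to Gaussian variables. Let
$$\psi(z)=(e^{\mu z-\mu^2/2}-1)\,\mathbf 1\big[|z-\mu/2|\le(\log2)/\mu\big].$$
Then $|\psi|\le1$. By the symmetry $z\mapsto\mu-z$, the function $\psi$ has mean zero under $N(0,1)$. Draw $T_\iota$ with density $1+\psi$ relative to $N(0,1)$ if $\iota$ is an edge, and with density $1-\psi$ otherwise.

A random edge indicator produces exactly $N(0,1)$. A planted edge produces $N(\mu,1)$, up to total variation $2e^{-c\log^2r}$. Hence $T\sim N(0,I)$ under the null, and $T\sim N(\mu\mathbf 1_S,I)$ under the alternative, up to total variation $o(1)$.

Next draw the signs $\zeta$ and $2n$ uniform design points, and form the matrix $\Phi_{i\iota}=\zeta_\iota\phi_\iota(x_i)$. We use the matrix Chernoff bound [20]. It states that a sum of independent positive semidefinite $p\times p$ matrices, each of norm at most $J$, has norm above $t$ with probability at most $p2^{-t/J}$, provided that $t$ is at least six times the norm of the expected sum.

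Each row of $\Phi$ has squared norm at most $|\mathcal I|r^{-dq}\le|\mathcal I|\Gamma$, and $\|\mathbb E\Phi^T\Phi\|\le2n\Gamma$ by Lemma 5. Since $n\ge r|\mathcal I|$, we obtain $\|\Phi\|^2\le12n\Gamma$ with probability $1-o(1)$. On this event, (6) shows that $A=\kappa\Phi/(\mu\sigma)$ has norm at most $1/2$. With an independent standard Gaussian vector $g$, set
$$y=\sigma\big(AT+(I-AA^T)^{1/2}g\big).$$
By (5), the pairs $(x_i,y_i)$ are within total variation $o(1)$ of a regression sample. The regression function is zero under the null and $f_S$ under the alternative.

#### 4.2.4 The test

Run the estimator on the first $n$ pairs, clip the result to $[-\epsilon,\epsilon]$, and call it $\hat f$. Reject the null if
$$\frac1n\sum_{i>n}y_i\hat f(x_i)>\mu^3\epsilon^2.$$
Given $\hat f$, this statistic has standard deviation at most $2\epsilon/\sqrt{\bar n}\le2\epsilon^2/\sqrt r$.

Under the null, its mean is zero. Under the alternative, Lemma 4 and Markov's inequality give $\|\hat f-f_S\|_2\le\|f_S\|_2/2$ with probability $1-o(1)$. The mean is then $\langle\hat f,f_S\rangle\ge\|f_S\|_2^2/2\ge c\mu^2\epsilon^2$.

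Both error probabilities thus tend to zero. Every step takes time polynomial in $r$, which contradicts Conjecture HPC. ∎

### 4.3 Proof of Theorem 3

Use the charts for smoothness $\alpha$ at resolution $\lambda=\bar n^{-1/(2+D_+)}$. Write $f^*=F(u)$. On each cell, round the coefficients of the Taylor polynomial of $u/\lambda$ to integers. This gives a *true chart* with $|u/\lambda-P|\le C$, so that
$$|f^*-F(\lambda b)|\le C\lambda\quad\text{on each of its bins }E_b.\tag{7}$$

Partition the range of every chart as in Lemma 1. A *piece* $e$ is a chart together with one of its intervals $I$ on which the volumes lie in $(v/2,v]$. The *type* of the piece is $(I,v)$. We estimate by zero on the remaining bins, whose total volume over the true charts is at most $Cm^dNn^{-2}\le C/n$.

Let $\bar f_e\in\mathbb R^I$ be the vector of averages of $f^*$ over the bins of $e$. A subsample of size $n'$ gives the unbiased estimate with entries
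$$\hat f_{e,b}=\frac1{n'\operatorname{vol}(E_b)}\sum_iy_i\mathbf 1[x_i\in E_b].$$
The bins are disjoint, so its covariance has norm at most $4\sigma^2/(n'v)$. Put $s^2=\sigma^2\log n/(nv)$. We divide the sample into three equal parts.

*Matching.* Consider two pieces $e,e'$ of the same type, and let $\Delta=\bar f_e-\bar f_{e'}$. The inner product of two independent estimates of $\Delta$, each from $n'\asymp n/\log n$ observations, has mean $\|\Delta\|^2$ and variance at most $C(s^2\|\Delta\|^2+s^4|I|)$.

Let $\hat T$ be the median of $C\log n$ independent copies, computed from the first part of the sample. By Chebyshev's inequality and a union bound, with probability at least $1-1/n$ all pairs satisfy
$$\big|\hat T-\|\Delta\|^2\big|\le\tfrac12\|\Delta\|^2+Cs^2\sqrt{|I|}.$$
Declare a match if $\hat T\le C_1(\lambda^2|I|+s^2\sqrt{|I|})$, for a large constant $C_1$. By (7), any two true pieces of the same type match. Conversely, every match has $\|\Delta\|^2\le C(\lambda^2|I|+s^2\sqrt{|I|})$.

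*Averaging.* For each piece $e$, take $e$ itself and one match from every other cell that contains one. Average their estimates, computed from the second part of the sample.

Suppose that $e$ is true, and let $k_{I,v}$ be the number of true pieces of its type. At least $k_{I,v}$ pieces are averaged, and they lie in disjoint cells. The expected squared distance of the average from $\bar f_e$ is therefore at most
$$C\Big(\lambda^2|I|+s^2\sqrt{|I|}+\frac{s^2|I|}{k_{I,v}}\Big).$$

Each chart now carries a candidate function on its cell, which we clip to $[-1,1]$. Multiply the last bound by $v$ and sum over the true pieces. There are $O(m^d\log^2n)$ of them, they satisfy $\sum v|I|\le2$, and the sum of $|I|$ over all types is $O(\lambda^{-1}\log^2n)$. By (7) and (2), the true candidates have total risk at most
$$C\lambda^2+\frac{C\log^3n}{\bar n}\Big(m^d\sqrt N+\frac1\lambda\Big)\le C\lambda^2\log^3n.$$

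*Selection.* On each cell, choose the candidate with least squared error on the third part of the sample. The excess loss of a candidate $g$, restricted to the cell $c$, has mean $\|g-f^*\|^2_{L^2(c)}$, variance at most $C\sigma^2$ times its mean, and sub-exponential scale $C\sigma$.

By Bernstein's inequality and a union bound over the polynomially many candidates, the selected one has risk at most a constant times that of the true candidate, plus $C\log n/\bar n$. Summing over the $m^d$ cells completes the proof. ∎

## 5 Discussion

Under Conjecture HPC, we have determined the polynomial-time exponent of smooth nested additive models in large dimension, and of models with a Lipschitz link in every dimension. Two layers already give the full difficulty of the problem. Compared with unstructured regression, efficient methods can divide the dimension by about $\beta$, and no more.

Several cases remain open.

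- With unit noise and $D>2\gamma$, our reduction shows only that the exponent is at most $1/2$. The sharp value is supported there by Proposition 1, which concerns low-degree tests and binary responses.
- The bounds do not match for $\beta\le2$, or for smooth links when $D<2\beta$.
- We have not determined the exponent for networks whose units are general functions of several variables, although Theorem 2 applies to them.

## A Proof of Lemma 2

Fix $\delta$ and $I$, and let $Z_{\theta,b}=\frac1n\sum_iw_i\phi_{\theta,b}(x_i)$. We have $m^d|I|\le C\lambda^{-(\bar D+1/2)}\le n^{1-c}$ for small $\tau$. By Bernstein's inequality, with probability $1-n^{-A}$ for any fixed $A$, every bin that appears in $\Theta_I$ contains at most $Cn/(m^d|I|)$ design points.

Condition on such a design. The $Z_{\theta,b}$ are then Gaussian with variance at most $s^2=C/(nm^d|I|)$. For fixed $\theta$, they are independent over $b$. Rows $Z_\theta$ that belong to different cells are also independent.

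With probability $1-n^{-A}$, all rows satisfy $\|Z_\theta\|^2\le Cs^2|I|\log n$. For rows in different cells, given $Z_{\theta'}$, the product $\langle Z_\theta,Z_{\theta'}\rangle$ is Gaussian with variance at most $s^2\|Z_{\theta'}\|^2$. A union bound therefore gives
$$|\langle Z_\theta,Z_{\theta'}\rangle|\le Cs^2\Lambda_{\theta\theta'}\log n\qquad\text{for all }\theta,\theta'.$$

Let $(Q,R)$ attain the minimum that defines $\|M\|_I$. Positive semidefiniteness, applied to each column $b$, and the Cauchy–Schwarz inequality yield
$$|\langle Z,M\rangle|\le\Big(\sum_{\theta,\theta'}Q_{\theta\theta'}\langle Z_\theta,Z_{\theta'}\rangle\Big)^{1/2}(\operatorname{tr}R)^{1/2}\le Cs\sqrt{\log n}\,\|M\|_I.$$
Summing over $\delta$ and $I$ gives the claimed bound outside an event of arbitrarily small polynomial probability. That event contributes negligibly to the expectation, because $|M_{\theta,b}|\le\|M\|_I$ implies $\|f_M\|_\infty\le n^{O(1)}\mathcal P(M)$. ∎

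## B Proof of Lemma 3

### B.1 Decomposition into scales

Let $g^\delta$ be the convolution of $g\in\mathbb B^\beta$ with a smooth compactly supported kernel of bandwidth $\delta$ and order $\lceil\beta\rceil$. Set $g^2=0$, and let $\Delta=g^\delta-g^{2\delta}$. The standard kernel estimates give $g^\delta\in C\mathbb B^\beta$ and, for all $k\ge0$,
$$\|g-g^\delta\|_\infty\le C\delta^\beta,\qquad\|(g^\delta)^{(k)}\|_\infty\le C_k\delta^{-(k-\beta)_+},\qquad\|\Delta^{(k)}\|_\infty\le C_k\delta^{\beta-k}.\tag{8}$$

Let $f^\delta$ be the network with every $g_{vu}$ replaced by $g^\delta_{vu}$. Then $\|f^*-f^{\delta_0}\|_\infty\le C\delta_0^\beta$ and $f^{\delta_0}=\sum_\delta(f^\delta-f^{2\delta})$.

Interpolate linearly between the univariate functions of $f^{2\delta}$ and those of $f^\delta$. By the chain rule, $f^\delta-f^{2\delta}$ is an average, over the interpolating networks, of
$$\sum_{u<v}A_v\,\Delta_{vu}(z_u),\qquad\text{where}\quad A_{d+L}=1,\quad A_u=\sum_{v>u}A_v\,g'_{vu}(z_u).\tag{9}$$
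The functions $g_{vu}$ of an interpolating network lie in $C\mathbb B^\beta$ and satisfy the middle bound in (8).

We will approximate each term of (9), to within $C\delta^\beta/n$, by a function $f_M$ with
$$\mathcal P(M)\le C\delta^\beta\lambda^{-\bar D/2}\log^2n.\tag{10}$$
This suffices, by the convexity of $\mathcal P$. Indeed, since $\bar D\ge2\beta$, the sum of (10) over $\delta$ is at most $Cn^{\tau\bar D/2}\delta_0^{\beta-\bar D/2}\log^3n\le\varrho$.

### B.2 The network on one cell

Fix a cell. Write $h\preceq U$ if $h$ is within $CU/n$, uniformly, of a linear combination of indicators of simple sets whose coefficients have absolute sum at most $CU$. If $h\preceq U$ and $h'\preceq U'$, then $h+h'\preceq U+U'$ and $hh'\preceq UU'$, after enlarging $C_0$. We use these rules a bounded number of times.

Let $p$ be a polynomial of bounded degree with bounded coefficients, taking values in an interval $J$ with $n^{-O(1)}\le|J|\le C$. For any smooth function $G$ on $J$,
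$$G(p)\preceq\sup_J|G|+|J|\sup_J|G'|.\tag{11}$$
To see this, round the coefficients of $p$ to obtain a rational polynomial $\tilde p$ within $|J|/n$ of it. Choose rational thresholds $t_1<t_2<\cdots$ in $J$ with spacing of order $|J|/n$, and use the approximation $G(t_1)+\sum_i(G(t_{i+1})-G(t_i))\mathbf 1[\tilde p\ge t_{i+1}]$.

*Claim.* Every unit can be written as $z_v=p_v+e_v$ with $e_v\preceq\lambda$. Here $p_v$ is a polynomial of bounded degree in the local coordinates, with constant term $O(1)$ and other coefficients $O(1/m)$. Moreover, $A_v\preceq1$.

The decomposition is trivial for the inputs. Suppose that it holds for $z=p+e$, and let $g$ be one of the univariate functions. The values of $p$ lie in an interval $J$ of length $C/m\le C\delta^{1/\beta}$. By (8) and (11), for $k\ge1$,
$$g^{(k)}(p)\preceq\delta^{-(k-\beta)_+}+\delta^{1/\beta-(k+1-\beta)_+}\le2\delta^{1-k},\tag{12}$$
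where we used $\beta\ge1$ and $\beta+1/\beta\ge2$.

Fix an integer $k_0\ge1+1/\tau$. Since $\lambda/\delta=n^{-\tau}$, Taylor's theorem gives
$$g(z)=g(p)+\sum_{1\le k<k_0}\frac{g^{(k)}(p)\,e^k}{k!}+O(\lambda/n).$$
By (12), the $k$-th summand is $\preceq\delta^{1-k}\lambda^k\le\lambda$.

Let $T$ be the Taylor polynomial of $g$ at $p(0)$, of degree $\lceil\beta\rceil-1$. On $J$, we have $|g-T|\le Cm^{-\beta}$ and $|(g-T)'|\le Cm^{1-\beta}$. Hence (11) gives $g(p)-T(p)\preceq m^{-\beta}\le\lambda$. The polynomial $T(p)$ has the required form, which proves the decomposition by induction.

The same expansion applied to $g'$, together with (12), gives $g'(z)\preceq\sum_{k<k_0}\delta^{-k}\lambda^k\le k_0$. The recursion in (9) then yields $A_v\preceq1$, and the claim follows.

### B.3 Sharing across cells

Fix a term $A_v\Delta(z_u)$ of (9). On each cell, round the coefficients of $p_u/\lambda$ to integers. This gives a chart $P$ with $e':=z_u/\lambda-P\preceq1$. Expanding $\Delta$ around $\lambda\lfloor P\rfloor$, we obtain
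$$A_v\Delta(z_u)=\sum_{k+l<k_0}\xi^{k,l}_{\lfloor P\rfloor}\,\{P\}^k\,A_v(e')^l+O(\delta^\beta/n),\qquad\xi^{k,l}_b=\frac{\lambda^{k+l}\Delta^{(k+l)}(\lambda b)}{k!\,l!}.$$
Here $A_v(e')^l\preceq1$ and $|\xi_b^{k,l}|\le C\delta^\beta$. The essential point is that $\xi^{k,l}$ does not depend on the cell.

Partition the range of each of these charts as in Lemma 1. The bins of each interval $I$ have volume at most $2m^{-d}/|I|$, so the chart is admissible in $\Theta_I$. Let $k_I$ be the number of cells whose partition contains $I$. Then $\sum_Ik_I\le Cm^d\log^2n$.

For fixed $(k,l)$, the corresponding summand is within $C\delta^\beta/n$ of a function $f_M$ with rank-one blocks $M^{\delta,I}=z\xi^T$. The vector $z$ is supported on $k_I$ cells, and it has $\ell_1$-norm at most $C$ on each of them. Taking $Q=tzz^T$ and $R=\xi\xi^T/t$, and optimizing over $t>0$, gives
$$\|z\xi^T\|_I\le\|\xi\|_2\Big(\sum_{\theta,\theta'}\Lambda_{\theta\theta'}|z_\theta z_{\theta'}|\Big)^{1/2}\le C\delta^\beta\sqrt{|I|}\,\Big(\sqrt{|I|k_I}+|I|^{1/4}k_I\Big).$$

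The lengths of all the available dyadic intervals sum to $O(\lambda^{-1}\log n)$, and each length is $O(N)$. By the Cauchy–Schwarz inequality,
$$\mathcal P(M)\le C\delta^\beta\log^2n\,\big(\lambda^{-1/2}+m^{d/2}N^{1/4}\big).$$
In view of (2), this proves (10). ∎

## C Proof of Lemma 4

Every $\omega\in W_{ji}$ is at most $r^{-(\alpha-1)(i+2\ell)}$. Since $\alpha>2$, it follows that
$$|\omega g_i^{(p)}|\le C_p\,r^{(i+\ell)(p-\alpha)}\qquad\text{for all }p\ge0.\tag{13}$$
The coefficient of $g_i$ in $f_j$ changes only where $g_i$ vanishes identically nearby. Hence $f_j$ is smooth, with $f_j'=1+o(1)$. Interpolating between consecutive orders in (13) bounds its Hölder norm of any order $\alpha'\le\alpha$ by a constant, on bounded intervals.

For the link, Hoeffding's inequality on a grid of polynomial size shows that, with probability $1-o(1)$,
$$|F^{(p)}|\le C\kappa\,\Omega^p\sqrt{r^{q'}\log r}=\frac{C\,\Omega^{p-\gamma}}{\sqrt{\log r}}\qquad\text{on }[-2,d+2],\quad\text{for }p\le\lceil\gamma\rceil.$$
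Thus $\|f_S\|_\infty\le\epsilon$. After multiplication by fixed smooth cutoffs, which leaves $f_S$ unchanged, we have $f_j\in C\mathbb B^{\alpha'}$ and $F\in o(1)\mathbb B^\gamma$. Replacing $f_j$ by $f_j/C$ and $F(t)$ by $F(Ct)$ places $f_S$ in the class.

For the lower bound, fix $x_2,\dots,x_d$. Since $f_1'=1+o(1)$, we have $\int f_S^2\,dx_1\ge\frac12\int_JF^2$ for some interval $J$ of length $1/2$. The elements of $V$ are at least $r$, and they are at least $r$ apart. Integrating $F^2$ against a translate of a fixed smooth bump supported in $J$, all oscillating terms are $O(\kappa^2r^{-A})$ for every $A$. The remaining terms contribute at least $c\kappa^2r^{q'}=c\mu^2\epsilon^2$. ∎

## D Proof of Lemma 5

### D.1 Reduction to small cubes

Features with different arrays $\mathbf c$ have disjoint supports, so we fix $\mathbf c$. Let $n_i$ be the integer nearest to $r^it$, so that $|n_{i+1}-rn_i|\le(r+1)/2$. Given $n_i$ and the residue of $n_{i+1}$, there are at most two possibilities for $n_{i+1}$. The set $\{\mathbf c(x)=\mathbf c\}$ is therefore covered by $O(1)$ cubes of side $r^{-q}$. It is thus covered by cubes of side $h=r^{-q-\ell}$ with total volume $O(r^{-dq})$.

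Fix one of these small cubes, and let $J_1\times\dots\times J_d$ be the concentric cube of side $2h$. Let $\chi$ be a product of non-negative smooth bumps at scale $h$, supported in the larger cube and at least one on the smaller. The coefficients are real and cosines are real parts of exponentials, so it suffices to prove
$$\int\chi\,\Big|\sum_{\omega,\nu}e_{\omega,\nu}\,e^{\mathrm i\nu\sum_jf_{j,\omega}(x_j)}\Big|^2dx\le Ch^dK^{d(q/\ell+1)}\|e\|_2^2.\tag{14}$$

### D.2 Few levels are non-linear

Call level $i$ *bad* for coordinate $j$ if $r^it$ is within $r^{-\ell}$ of a half-integer for some $t\in J_j$. If the level is not bad, then $g_i'=1$ on $J_j$.

Suppose that $i$ is bad and that $i<i'<i+\ell$, with $i'\le q$. Because $r$ is even, $r^{i'}t$ is within $3/r$ of an integer for all $t\in J_j$, so $i'$ is not bad. Each coordinate therefore has at most $q/\ell+1$ bad levels.

Group the pairs $(\omega,\nu)$ according to the values of $\omega_{ji}$ at the bad levels. There are at most $K^{d(q/\ell+1)}$ groups. By the Cauchy–Schwarz inequality, (14) follows once we show that the Gram matrix of each group has norm $O(h^d)$. Its diagonal entries are $O(h^d)$, and its dimension is polynomial in $r$. It remains to show that its other entries are $O(h^dr^{-A})$ for every $A$.

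### D.3 Separation within a group

Let $(\omega,\nu)\ne(\omega',\nu')$ belong to the same group, and let $s$ be the first slot at which any of their digits differ. The Gram entry is a product over $j$ of one-dimensional integrals with phases $\Psi_j=\nu f_{j,\omega}-\nu'f_{j,\omega'}$.

The slopes agree at the bad levels. On $J_j$, the difference $f_{j,\omega}-f_{j,\omega'}$ is therefore affine, with slope $\sum_i(\omega_{ji}-\omega'_{ji})$. By (13),
$$\Psi_j'=(\nu-\nu')(1+o(1))+\nu'\sum_i(\omega_{ji}-\omega'_{ji}).$$

Recall that the slots beyond $s$ contribute $o(\vartheta^s)$. There are two cases.

- If $\nu$ and $\nu'$ differ at slot $s$, choose $j\equiv s\pmod d$. This coordinate leaves slot $s$ empty, so the first term dominates.
- Otherwise, choose a coordinate $j$ whose slopes differ at slot $s$. Then the second term dominates.

In both cases, $|\Psi_j'|\ge\Omega\vartheta^s/2$ throughout $J_j$.

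For $p\ge2$, we have $\Psi_j^{(p)}=(\nu-\nu')f_{j,\omega}^{(p)}$. Here $|\nu-\nu'|\le2\Omega\vartheta^{s-1}$, and (13) gives $|f^{(p)}_{j,\omega}|\le C_p\vartheta h^{1-p}$. Now rescale $J_j$ to $[-1,1]$ and put $\Xi=\Omega\vartheta^sh$. The phase has first derivative at least $\Xi/2$ in absolute value, and its higher derivatives are $O(\Xi)$.

Since $s\le d(q+2\ell+1)$, we have $\Xi\ge r^{\ell+1}$. Repeated integration by parts bounds the $j$-th integral by $C_Ah\,\Xi^{-A}$. The other $d-1$ integrals are $O(h)$, which completes the proof. ∎

## E Proof of Proposition 1

Increase $\alpha$ as in Section 4.2, so that the first condition in (4) holds and $D$ is slightly below $D'$. Use the prior $f=f_S$, with random $S$ and $\zeta$. We always have $|f|\le\kappa r^{q'}\le1$, so the binary model is well defined.

Take $n=\lfloor r^{-\tau}/(\kappa^2\Gamma)\rfloor$. As in Section 4.2.2, the ratio $\log n/\log\Omega$ can be made arbitrarily close to $2\gamma+D$. Part (a) then follows from Lemma 4.

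The likelihood ratio is the prior mean of $\prod_i(1+y_if(x_i))$. Let $f'=f_{S'}$ be an independent draw from the prior. Under the null, the part of the likelihood ratio with degree between $1$ and $j_0$ in the responses has squared norm
$$\sum_{j=1}^{j_0}\binom nj\,\mathbb E\langle f,f'\rangle^j.\tag{15}$$
Applying Lemma 5 in each tensor factor gives
$$\mathbb E\langle f,f'\rangle^j=\|\mathbb Ef^{\otimes j}\|_2^2\le(\kappa^2\Gamma)^j\,\|\mathbb E\mathbf 1_S^{\otimes j}\|_2^2=(\kappa^2\Gamma)^j\,\mathbb E|S\cap S'|^j.$$

The overlap $|S\cap S'|$ is a product of $k$ independent $\mathrm{Bin}(r,1/K)$ variables. Each has mean at most one, and hence $j$-th moment at most $j^j$. Thus (15) is at most $\sum_{j\le j_0}(r^{-\tau}j^k)^j$, which tends to zero for $j_0=r^{\tau/(2k)}$. Part (b) follows from the Cauchy–Schwarz inequality. ∎

## References

1. B. Bauer and M. Kohler. On deep learning as a remedy for the curse of dimensionality in nonparametric regression. *Annals of Statistics*, 47, 2019.
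2. M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. *COLT*, 2020.
3. M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. *COLT*, 2018.
4. A. Buades, B. Coll and J.-M. Morel. A non-local algorithm for image denoising. *CVPR*, 2005.
5. V. Chandrasekaran and M. I. Jordan. Computational and statistical tradeoffs via convex relaxation. *PNAS*, 110, 2013.
6. G. Comte, J.-M. Lion and J.-P. Rolin. Nature log-analytique du volume des sous-analytiques. *Illinois Journal of Mathematics*, 44, 2000.
7. A. Daniely and G. Vardi. From local pseudorandom generators to hardness of learning. *COLT*, 2021.
8. A. d'Aspremont, L. El Ghaoui, M. I. Jordan and G. Lanckriet. A direct formulation for sparse PCA using semidefinite programming. *SIAM Review*, 49, 2007.
9. L. van den Dries and C. Miller. Geometric categories and o-minimal structures. *Duke Mathematical Journal*, 84, 1996.
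10. M. Giordano, K. Ray and J. Schmidt-Hieber. On the inability of Gaussian process regression to optimally learn compositional functions. *NeurIPS*, 2022.
11. J. L. Horowitz and E. Mammen. Rate-optimal estimation for a general class of nonparametric regression models with unknown link functions. *Annals of Statistics*, 35, 2007.
12. A. B. Juditsky, O. V. Lepski and A. B. Tsybakov. Nonparametric estimation of composite functions. *Annals of Statistics*, 37, 2009.
13. D. Kunisky, A. S. Wein and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
14. Z. Liu et al. KAN: Kolmogorov–Arnold networks. *ICLR*, 2025.
15. Z. Ma and Y. Wu. Computational barriers in minimax submatrix detection. *Annals of Statistics*, 43, 2015.
16. G. Raskutti, M. J. Wainwright and B. Yu. Minimax-optimal rates for sparse additive models over kernel classes via convex programming. *Journal of Machine Learning Research*, 13, 2012.
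17. J. Schmidt-Hieber. Nonparametric regression using deep neural networks with ReLU activation function. *Annals of Statistics*, 48, 2020.
18. O. Shamir. Discussion of [17]. *Annals of Statistics*, 48, 2020.
19. C. J. Stone. Additive regression and other nonparametric models. *Annals of Statistics*, 13, 1985.
20. J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Foundations of Computational Mathematics*, 12, 2012.
21. A. Zhang and D. Xia. Tensor SVD: statistical and computational limits. *IEEE Transactions on Information Theory*, 64, 2018.
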